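\documentclass[11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bfone}{\mathbf{1}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\Exp}{\mathop{\mathbb{E}}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[M\"obius function and binary digits]{M\"obius disjointness for polynomials in the binary digits up to the critical degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
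We give a criterion for a function of the $n$ binary digits of an integer to be orthogonal to the M\"obius function. As an application, the Fourier--Walsh spectrum of the M\"obius function concentrates at level $n/2$. Hence the M\"obius function is orthogonal to all real polynomials of degree at most $(\frac12-\epsilon)n$ in the digits, and the constant $\frac12$ is best possible. The proof uses the recently established zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Let $\mu$ be the \emph{M\"obius function} and $\lambda$ the \emph{Liouville function}, both set to $0$ on the nonpositive integers. The \emph{M\"obius Randomness Law} \cite[Section 13.1]{IK04} predicts that $\mu$ is asymptotically orthogonal to every sequence of low complexity. In Sarnak's conjecture, complexity means topological entropy. Kalai \cite{Kal11} proposed to measure instead how hard it is to compute the sequence from the binary digits of its argument.

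Throughout, $N=2^n$, and we identify $x=\sum_{i=0}^{n-1}x_i2^i\in[0,N)$ with its string of digits. The symbol $\Exp$ denotes an average over a finite set, and $e(\theta)=\exp(2\pi i\theta)$. For $S\subset\{0,\dots,n-1\}$, the \emph{Walsh character} $w_S$ and the \emph{Fourier--Walsh coefficient} of a function $g$ are
$$w_S(x)=(-1)^{\sum_{i\in S}x_i},\qquad \wh g(S)=\Exp_{0\le x<N}g(x)w_S(x).$$
The number $|S|$ is the \emph{level} of $S$. A function is a polynomial of degree at most $d$ in the digits exactly when its coefficients vanish above level $d$. Many classes of easily computed functions are well approximated by polynomials of low degree, so Kalai's questions lead to the following one.

\begin{problem}\label{Prob}
Determine for which $d=d(n)$ one has $\sum_{|S|\le d}\wh\mu(S)^2\to0$. Equivalently, determine up to which degree $\mu$ is orthogonal to all polynomials in the digits with mean square at most $1$.
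\end{problem}

Green \cite{G12} bounded the coefficients at low levels and deduced that $\mu$ is orthogonal to circuits of bounded depth and polynomial size. Building on Mauduit and Rivat \cite{MR10}, Bourgain \cite{B13a} proved that $|\wh\mu(S)|\le2^{-n^{1/10}}$ for all $S$ when $n$ is large. He showed in \cite{B13b} that $d=n^{2/3-\epsilon}$ is admissible in Problem \ref{Prob}, and studied the low levels further in \cite{B16}. His estimates are used in the recent work of Kalai, Kumar and Volk on algebraic circuits \cite{KKV26}. To our knowledge, no earlier result goes beyond a small constant multiple of $n$, even under the Generalized Riemann Hypothesis.

A random function has almost all of its mass at levels close to $n/2$. One is therefore led to ask \emph{whether the threshold in Problem \ref{Prob} is $n/2$}. There are $N^{1-O(\epsilon^2)}$ sets below level $(\frac12-\epsilon)n$, so an answer based on individual coefficients would need essentially square-root cancellation in each of them. We answer the question without such bounds.

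\begin{theorem}\label{ThmWalsh}
Let $f\in\{\mu,\lambda\}$. For every $\epsilon>0$,
$$\lim_{n\to\infty}\ \sum_{S:\ \left||S|-n/2\right|\ge\epsilon n}\wh f(S)^2=0.$$
\end{theorem}

The total mass $\sum_S\wh\mu(S)^2$ tends to $6/\pi^2$. Thus $d=(\frac12-\epsilon)n$ is admissible in Problem \ref{Prob} and $d=(\frac12+\epsilon)n$ is not.

The proof relies on one recent result, the zero-free half-plane $\Re s>7/8$ for Dirichlet $L$-functions \cite{O26a}. This is a preprint accompanied by a Lean formalization. We state it as Theorem \ref{ThmQRH} and use it only in Section \ref{SecShort}.

Theorem \ref{ThmWalsh} is a special case of a criterion about short segments. For $k\ge1$ and $0\le i\le n-k$, an \emph{$(i,k)$-segment} is a progression
$$\{y+2^ij:\ 0\le j<2^k\}\subset[0,N),\qquad y_i=y_{i+1}=\dots=y_{i+k-1}=0.$$
These segments partition $[0,N)$. The restriction of a function to one of them is a vector in $\bC^{2^k}$, indexed by $j$. In Sections 1 and 2 we write $\|g\|^2=\Exp_{0\le x<N}|g(x)|^2$.

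\begin{theorem}\label{ThmCriterion}
Let $f\in\{\mu,\lambda\}$ and fix $k,r\ge1$. For each $n$ and each $0\le i\le n-k$, choose any subspace $V_{n,i}\subset\bC^{2^k}$ of dimension at most $r$. Let $\Pi_i$ be the orthogonal projection onto the functions on $[0,N)$ whose restriction to every $(i,k)$-segment lies in $V_{n,i}$. Then
$$\limsup_{n\to\infty}\ \Exp_{0\le i\le n-k}\|\Pi_if\|^2\le r2^{-k}.$$
\end{theorem}

We obtain this criterion from the following estimate for correlations, which is the main technical result.

\begin{theorem}\label{ThmCorr}
Let $f\in\{\mu,\lambda\}$, let $h\neq0$ be an integer and let $\alpha\in\bZ[\frac12]$. Then
$$\lim_{n\to\infty}\ \Exp_{0\le i<n}\left|\Exp_{1\le x\le N}f(x)f(x+2^ih)\,e(\alpha x/2^i)\right|=0.$$
\end{theorem}

The two-point Chowla conjecture for a fixed shift was proved by Tao \cite{T16} with logarithmic weights and by OpenAI \cite{O26b} without them. Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT15} proved it on average over an interval of shifts. These results do not cover Theorem \ref{ThmCorr}, in which there are only $\log_2N$ shifts and most of them are as large as a power of $N$. On the other hand, we give no rate of convergence and no result for an individual $i$. Polynomials over $\mathbb F_2$ are also outside the scope of the method.

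The plan of the proof comes from the work of Huang, Wang and Zhang \cite{HWZ19} on systems with discrete spectrum. They cut an orbit into short segments and approximate most segments by combinations of finitely many fixed exponentials, with coefficients that vary from segment to segment. They then apply the averaged short interval estimate of \cite{MRT15} to each exponential. Here the segments are taken at every digit position $i$, and the exponentials are replaced by the Walsh characters on $k$ digits whose level is far from $k/2$. These span a small fraction of $\bC^{2^k}$, and any $w_S$ of atypical level restricts to one of them at a positive proportion of the positions. Theorem \ref{ThmCorr} takes the place of the estimate of \cite{MRT15}.

To prove Theorem \ref{ThmCorr}, we extract a small prime factor $p$ from the variable, as in the criterion of Daboussi, K\'atai and Bourgain--Sarnak--Ziegler \cite{K86,BSZ13}. A combination of shifts that is divisible by $p$ can then be divided by $p$. When $\alpha=0$, we multiply it by a second prime $q$, and positivity lets us replace $q$ by an arbitrary integer. This leads to short arithmetic progressions, which we treat by the method of Matom\"aki and Radziwi\l\l\ \cite{MR16}; compare \cite{KMT23}. When $\alpha\ne0$, dividing by different primes produces time-frequency shifts that are far from commuting, and an uncertainty principle shows that few of them can correlate with a given vector.

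\section{Consequences of Theorem \ref{ThmCorr}}

\subsection{Direct consequences of Theorem \ref{ThmCorr}}

\begin{proof}[Proof of Theorem \ref{ThmCriterion}]
For $0\le j<2^k$ let $I_j=[j2^{-k},(j+1)2^{-k})$, viewed in $\bT=\bR/\bZ$. An integer $x$ has index $j$ in its $(i,k)$-segment exactly when $x/2^{i+k}\in I_j$. Let $(\pi_i(j,j'))$ be the matrix of the orthogonal projection of $\bC^{2^k}$ onto $V_{n,i}$. Then
$$\|\Pi_if\|^2=\sum_{j,j'}\pi_i(j,j')\Exp_{0\le x<N}\bfone_{I_j}(x/2^{i+k})f(x)f\big(x+2^i(j'-j)\big).$$
The diagonal entries are nonnegative and sum to at most $r$, so the terms with $j=j'$ contribute at most $r2^{-k}$.

Now fix $j\ne j'$ and $\eta>0$, and note that $|\pi_i(j,j')|\le1$. Choose trigonometric polynomials $\phi_1,\phi_2$ with $|\bfone_{I_j}-\phi_1|\le\phi_2$ and $\int_\bT\phi_2\le\eta$. As soon as $2^{i+k}$ exceeds the degree of $\phi_2$, replacing $\bfone_{I_j}$ by $\phi_1$ changes the average over $x$ by at most $\eta$. Each term of $\phi_1(x/2^{i+k})$ is a multiple of $e(\alpha x/2^i)$ with $\alpha\in2^{-k}\bZ$. By Theorem \ref{ThmCorr} with $h=j'-j$, the pair $(j,j')$ therefore contributes at most $\eta+o(1)$ in absolute value, on average over $i$. Since $\eta$ is arbitrary, the theorem follows.
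\end{proof}

For $S\subset\{0,\dots,n-1\}$ write $S_i=\{0\le l<k:\ i+l\in S\}$. The restriction of $w_S$ to an $(i,k)$-segment is $\pm w_{S_i}$. Hence, if $V_{n,i}$ is spanned by the $w_T$ with $T$ in a family $\mathcal T_i$ of subsets of $\{0,\dots,k-1\}$, then
\begin{equation}\label{EqProj}
\|\Pi_if\|^2=\sum_{S:\ S_i\in\mathcal T_i}\wh f(S)^2.
\end{equation}
Also, uniformly in $S$,
\begin{equation}\label{EqDensity}
\Exp_{0\le i\le n-k}\frac{|S_i|}{k}=\frac{|S|}n+O\Big(\frac kn\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmWalsh}]
Fix $k$, and let every $\mathcal T_i$ be the family $\mathcal T$ of sets $T$ with $\big||T|-k/2\big|\ge\epsilon k/2$. Chebyshev's inequality gives $\#\mathcal T\le2^k/(\epsilon^2k)$.

Suppose that $\big||S|-n/2\big|\ge\epsilon n$, and let $\rho$ be the proportion of $i$ with $S_i\in\mathcal T$. By \eqref{EqDensity} we have $\rho/2+\epsilon/2\ge\epsilon-O(k/n)$, so $\rho\ge\epsilon/2$ for large $n$. By \eqref{EqProj} and Theorem \ref{ThmCriterion},
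$$\sum_{\left||S|-n/2\right|\ge\epsilon n}\wh f(S)^2\le\frac2\epsilon\Exp_{0\le i\le n-k}\|\Pi_if\|^2\le\frac2{\epsilon^3k}+o(1).$$
Now let $k\to\infty$.
\end{proof}

Letting the subspaces depend on $i$ shows that $\mu$ has cancellation on almost all subcubes, whatever fixed proportion less than $1$ of the digits is prescribed.

\begin{corollary}
Let $\epsilon>0$, and let $J_n\subset\{0,\dots,n-1\}$ satisfy $|J_n|\ge\epsilon n$. If $\|g_n\|\le1$ and $g_n$ does not depend on the digits in $J_n$, then $\Exp_{0\le x<N}\mu(x)g_n(x)\to0$.
\end{corollary}

\begin{proof}
Fix $k$, and call $i$ good if $|(J_n)_i|\ge\epsilon k/2$. By \eqref{EqDensity}, a proportion at least $\epsilon/3$ of the $i$ are good when $n$ is large. For good $i$, let $\mathcal T_i$ consist of the sets disjoint from $(J_n)_i$, and otherwise let $\mathcal T_i$ be empty. For good $i$ we have $\Pi_ig_n=g_n$, so $|\Exp\mu g_n|\le\|\Pi_i\mu\|$. Theorem \ref{ThmCriterion} gives $\limsup|\Exp\mu g_n|^2\le(3/\epsilon)2^{-\epsilon k/2}$, and $k$ is arbitrary.
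\end{proof}

\subsection{Applications to Boolean functions}

The \emph{total influence} of a real function $g$ on $[0,N)$ is $I(g)=\sum_S|S|\,\wh g(S)^2$.

\begin{corollary}\label{CorBoolean}
Let $\epsilon>0$ and let $g_n:[0,N)\to[-1,1]$. Then $\Exp_{0\le x<N}\mu(x)g_n(x)\to0$ in each of the following cases.
\begin{enumerate}
\item $g_n$ is computed by a decision tree of depth at most $(\frac12-\epsilon)n$.
\item $g_n$ is the acceptance probability of a quantum algorithm that makes at most $(\frac14-\epsilon)n$ queries to the digits.
\item $I(g_n)=o(n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1) the degree of $g_n$ is at most the depth of the tree. In case (2) it is at most twice the number of queries \cite{BBCMW01}. In case (3) the mass of $g_n$ at levels above $n/3$ is at most $3I(g_n)/n=o(1)$. In each case apply Parseval's identity, the Cauchy--Schwarz inequality and Theorem \ref{ThmWalsh}.
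\end{proof}

A Boolean circuit of depth $d\ge2$ and size $s$ has total influence $O_d((\log s)^{d-1})$ by \cite{Bop97}. So case (3) includes circuits of fixed depth $d$ and size $\exp(o(n^{1/(d-1)}))$.

We also obtain the average sensitivity of $\lambda$, and its noise stability at the critical noise rate.

\begin{corollary}
Let $x$ be uniformly distributed in $[0,N)$.
\begin{enumerate}
\item Flipping a uniformly random digit of $x$ changes $\lambda(x)$ with probability $\frac12+o(1)$.
\item Fix $t>0$, and obtain $y$ from $x$ by flipping each digit independently with probability $t/n$. Then the expectation of $\lambda(x)\lambda(y)$ tends to $e^{-t}$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the expected product of the two values is $\sum_S\wh\lambda(S)^2(1-2|S|/n)$. In (2), it is $\sum_S\wh\lambda(S)^2(1-2t/n)^{|S|}$. Both sums are evaluated by Theorem \ref{ThmWalsh}.
\end{proof}

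The limit $e^{-t}$ is just the limiting probability that no digit is flipped.

\section{Proof of Theorem \ref{ThmCorr}}

Fix $f$, $h$ and $\alpha$ as in the theorem, and let $n$ be large. For $X\ge1$ let $f_X=f\bfone_{[1,X]}$, a function on $\bZ$. From now on $\|u\|$ denotes the unnormalized $\ell^2(\bZ)$ norm of a sequence, or the $L^2(\bT)$ norm of a function on $\bT$. We put $\wt u(\theta)=\sum_xu(x)e(x\theta)$, and $\|\theta\|_\bT$ is the distance from $\theta$ to $\bZ$. Dirichlet convolution is denoted by $*$.

Replacing $f(x+2^ih)$ by $f_N(x+2^ih)$ changes at most $2^i|h|$ terms, and $\Exp_{i<n}2^i\le N/n$. It therefore suffices to prove that
\begin{equation}\label{EqGoal}
\Sigma:=\Exp_{0\le i<n}c_i\sum_{x}f_N(x)f_N(x+2^ih)\,e(\alpha x/2^i)=o(N),
\end{equation}
uniformly over complex numbers $c_i$ with $|c_i|\le1$.

\subsection{Approximation by bilinear sums}

\begin{lemma}\label{LemTK}
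Let $\cP$ be a set of primes not exceeding $\sqrt N$, with $\cL=\sum_{p\in\cP}1/p\ge1$. Then
$$\sum_{1\le x\le N}\Big|f(x)+\frac1\cL\sum_{p\in\cP,\ p\mid x}f(x/p)\Big|^2\ll\frac N\cL.$$
\end{lemma}

\begin{proof}
Let $\omega(x)$ count the $p\in\cP$ with $p\mid x$, and let $\omega^*(x)$ count those with $p^2\mid x$. Since $f(x/p)=-f(x)$ when $p\mid x$ and $p^2\nmid x$, the expression inside the absolute value is $f(x)(1-\omega(x)/\cL)+O(\omega^*(x)/\cL)$. We have $\sum_{x\le N}\omega^*(x)^2\ll N$, and the Tur\'an--Kubilius inequality gives
\begin{equation}\label{EqTK}
\sum_{1\le x\le2N}(\omega(x)-\cL)^2\ll N\cL.\qedhere
\end{equation}
\end{proof}

A \emph{block at scale $P$} is a sequence $\bfone_\cP*f_{N/P}$, where $\cP$ is the set of primes in an interval $(P,P']$ with $P'\le2P$. It is supported on $[1,2N]$ and its values are $O(n)$, so its norm is $O(n\sqrt N)$.

\begin{lemma}\label{LemBlocks}
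Fix $A\ge1$ and $B\ge3A$. For large $n$ there is a sequence $F$ with
$$\|f_N-F\|^2\ll\frac N{\log(B/A)},$$
which is a linear combination of $O_B(\log^2n)$ blocks at scales in $[n^A,n^B]$, with coefficients of modulus at most $1$. The constant implied by $\ll$ is absolute.
\end{lemma}

\begin{proof}
Use the primes in $(n^A,n^B]$, for which $\cL=\log(B/A)+o(1)$. Cut this range into $O_B(\log^2n)$ intervals $(P,P']$ with $P'\le(1+1/\log n)P$. Let $F$ be $-1/\cL$ times the sum of the corresponding blocks.

On $[1,N]$ the difference $f_N-F$ is the expression in Lemma \ref{LemTK}. The rest of the support of $F$ lies in $(N,N+N/\log n]$, where $|F|\le\omega/\cL$. By \eqref{EqTK} this part contributes $O(N/\log n+N/\cL)$.
\end{proof}

\subsection{Bounds on short averages}\label{SecShort}

We quote the following from \cite[Theorem 1.1]{O26a}.

\begin{theorem}[OpenAI]\label{ThmQRH}
No Dirichlet $L$-function, including $\zeta(s)$, has a zero with $\Re s>7/8$.
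\end{theorem}

We need two standard consequences. Let $\delta_\chi$ be $1$ for principal $\chi$ and $0$ otherwise. For $x\ge2$, every character $\chi$ modulo $Q$ and every real $\tau$,
\begin{gather}
\sum_{m\le x}f(m)\ll x^{9/10},\label{EqMertens}\\
\sum_{p\le x}\chi(p)p^{i\tau}\log p=\delta_\chi\frac{x^{1+i\tau}}{1+i\tau}+O\big(x^{9/10}\log(Q(2+|\tau|))\big).\label{EqPrimes}
\end{gather}
Both follow from Perron's formula, truncated at a height comparable to $x$, by moving the contour to $\Re s=8/9$. In $\Re s\ge8/9$, Theorem \ref{ThmQRH} gives $1/\zeta(s)\ll_\eta(2+|\Im s|)^\eta$ for every $\eta>0$, and $\frac{L'}L(s,\chi)+\frac{\delta_\chi}{s-1}\ll\log(Q(2+|\Im s|))$; see \cite[Chapters 12 and 13]{MV07} for these arguments.

Let $c_Q(m)=\sum_{d\mid(Q,m)}d\mu(Q/d)$ be the Ramanujan sum. Then
\begin{equation}\label{EqRam}
\sum_{m\le x}f(m)c_Q(m)\ll x^{9/10}Q^{1/5}.
\end{equation}
Indeed, $\lambda(dm)=\lambda(d)\lambda(m)$ and $\mu(dm)=\mu(d)\sum_{b\mid m,\ b\mid d^\infty}\mu(m/b)$. So \eqref{EqMertens} gives
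$$\sum_{m\le x/d}f(dm)\ll(x/d)^{9/10}\prod_{p\mid d}(1-p^{-9/10})^{-1},$$
and \eqref{EqRam} follows from the divisor bound.

\begin{proposition}\label{PropArcs}
Fix $B\ge20$. Let $F$ be a block at scale $P\in[n^{20},n^B]$, and let $1\le t\le N^2$ be an integer. Then
$$\int_{\|t\theta\|_\bT\le1/(8P)}|\wt F(\theta)|^2\di\theta\ll_BNP^{-1/10}.$$
\end{proposition}

\begin{proof}
Write $X=N/P$, $\beta=f_X$ and $F=\bfone_\cP*\beta$, so that $\wt F(\theta)=\sum_{p\in\cP}\wt\beta(p\theta)$. At most $2n$ primes divide $t$. Their part of $F$ has squared norm $O(n^2X)$, which is acceptable, so we delete them from $\cP$.

The domain of integration consists of the points $a/Q+y$ with $Q\mid t$, $a\in(\bZ/Q\bZ)^\times$ and $|y|\le1/(8Pt)$. As $F$ is real, it is enough to treat $y>0$. Fix a smooth $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. On the group $(\bZ/Q\bZ)^\times\times(0,\infty)$, with counting measure times $\di y/y$, define
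$$b_Q(a,y)=y^{1/2}\psi(4ty)\,\wt\beta(a/Q+y).$$
The arcs $a/Q+(0,1/(2t)]$ are disjoint as $Q$ and $a$ vary. Hence
\begin{equation}\label{EqbQ}
\sum_{Q\mid t}\|b_Q\|^2\le X,\qquad\sum_{Q\mid t}\|y\,\partial_yb_Q\|^2\ll\|\wt\beta\|^2+\|\wt\beta'\|^2\ll X^3.
\end{equation}
For $0<y\le1/(8Pt)$ we have
$$y^{1/2}\wt F(a/Q+y)=\sum_{p\in\cP}p^{-1/2}b_Q(pa,py).$$
The right side is a convolution on the group. By Plancherel's theorem, the integral to be estimated is
\begin{equation}\label{EqPlancherel}
\ll\sum_{Q\mid t}\frac1{\varphi(Q)}\sum_{\chi\bmod Q}\int_\bR|D(\chi,\tau)|^2\,|b_Q^*(\chi,\tau)|^2\di\tau,
\end{equation}
where
$$D(\chi,\tau)=\sum_{p\in\cP}\chi(p)p^{-1/2+i\tau},\qquad b_Q^*(\chi,\tau)=\sum_a\overline{\chi(a)}\int_0^\infty b_Q(a,y)y^{-i\tau}\frac{\di y}y.$$
Trivially $|D|^2\ll P$. Put $U=P^{1/20}$, and split \eqref{EqPlancherel} into three parts.

First let $|\tau|>N^2$. The transform of $y\,\partial_yb_Q$ is $i\tau b_Q^*$, so by \eqref{EqbQ} this part is $O(PX^3N^{-4})=O(1)$.

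Next let $|\tau|\le N^2$, with $\chi$ nonprincipal or $|\tau|\ge U$. By \eqref{EqPrimes} and partial summation, allowing for the deleted primes,
$$D(\chi,\tau)\ll nP^{2/5}+P^{1/2}/U\ll P^{9/20}.$$
By \eqref{EqbQ} this part is $O(P^{9/10}X)=O(NP^{-1/10})$.

Finally let $\chi$ be principal and $|\tau|<U$. Then
$$b_Q^*(\chi,\tau)=\sum_{m\le X}f(m)c_Q(m)V(m),\qquad V(z)=\int_0^\infty e(zy)\psi(4ty)y^{-1/2-i\tau}\di y.$$
Splitting the integral at $y=1/z$ and integrating by parts on $y>1/z$ gives $V(z)\ll Uz^{-1/2}$. The same bound holds for the integral $V_1$ defined with $y\psi'(y)$ in place of $\psi(y)$. The substitution $y\mapsto y/z$ shows that $zV'(z)=(-\frac12+i\tau)V(z)-V_1(z)$, so $V'(z)\ll U^2z^{-3/2}$. By \eqref{EqRam} and partial summation, $b_Q^*\ll U^2X^{2/5}Q^{1/5}$. This part is therefore
$$\ll PU^5X^{4/5}\sum_{Q\mid t}\frac{Q^{2/5}}{\varphi(Q)}\ll N^{4/5+o(1)},$$
by the divisor bound and $P\le n^B$. Adding the three parts completes the proof.
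\end{proof}

For an integer $L\ge1$ let $K_L(\theta)=|\Exp_{1\le q\le L}e(q\theta)|^2$. Then $\int_\bT|\wt F(\theta)|^2K_L(t\theta)\di\theta$ is the sum over $x$ of the squares of the short averages $|\Exp_{1\le q\le L}F(x+qt)|$.

\begin{corollary}\label{CorShort}
Fix $M\ge3$, and let $F_1$ be given by Lemma \ref{LemBlocks} with $(A,B)=(50,50M)$. For all integers $L\ge n^{100M}$ and $1\le|t|\le N^2$,
$$\int_\bT|\wt F_1(\theta)|^2K_L(t\theta)\di\theta\ll_MNn^{-4}.$$
\end{corollary}

\begin{proof}
Consider one block of $F_1$, at scale $P$. By Proposition \ref{PropArcs}, the set $\|t\theta\|_\bT\le1/(8P)$ contributes $O(Nn^{-5})$ to its integral. Elsewhere $K_L(t\theta)\ll(P/L)^2\le n^{-100M}$, which contributes $O(Nn^{2-100M})$. Now apply Minkowski's inequality to the $O_M(\log^2n)$ blocks.
\end{proof}

\subsection{Correlations without a twist}

\begin{proposition}\label{PropUntwisted}
The estimate \eqref{EqGoal} holds when $\alpha=0$.
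\end{proposition}

\begin{proof}
Fix $\epsilon>0$, and put
$$H(\theta)=\Exp_{0\le i<n}c_ie(2^ih\theta),\qquad\Omega=\{\theta\in\bT:\ |H(\theta)|>\epsilon\}.$$
Then $|\Sigma|=|\int_\bT H|\wt f_N|^2|\le\epsilon N+\int_\Omega|\wt f_N|^2$. We must show that the last integral is $o(N)$.

Fix $M\ge3$ and take $F_1$ as in Corollary \ref{CorShort}. Let $F_2$ be given by Lemma \ref{LemBlocks} with $(A,B)=(100M,100M^2)$. Put $G=\wt F_1\bfone_\Omega$. Then $\|G\|\ll\sqrt N$ and
\begin{equation}\label{EqTwoRanges}
\int_\Omega|\wt f_N|^2=\int_\bT\wt F_2\,\overline G+O\Big(\frac N{\sqrt{\log M}}\Big),
\end{equation}
with an absolute implied constant. In the rest of the proof, implied constants may depend on $\epsilon$, $M$ and $h$.

Let $F=\bfone_\cP*f_{N/P}$ be a block of $F_2$. Below, $p$ and $q$ run over $\cP$ unless stated otherwise. Put $G_p(\phi)=\frac1p\sum_{p\theta=\phi}G(\theta)$. Changing variables and applying the Cauchy--Schwarz inequality,
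\begin{equation}\label{EqBlockCS}
\Big|\int_\bT\wt F\,\overline G\Big|^2=\Big|\int_\bT\wt f_{N/P}\,\overline{\sum\nolimits_pG_p}\,\Big|^2\le\frac NP\sum_{p,q}|\langle G_p,G_q\rangle|.
\end{equation}

\smallskip
\emph{Step 1: a majorant for $\Omega$.} Let $\ell=\lceil200M^2\rceil+1$ and write $|H(\theta)|^{2\ell}=\sum_sa(s)e(s\theta)$. Then $\sum_s|a(s)|\le1$, and $a$ is supported on $|s|\le\ell|h|N\le N^2$.

A sum of $\ell$ powers of two is brought to its binary expansion by merging two equal powers at most $\ell-1$ times. Each exponent thus lies at most $\ell-1$ places below one of the at most $\ell$ nonzero digits of the sum. So a given integer has at most $\ell^{2\ell}$ ordered representations as such a sum, and for large $n$
$$|a(0)|\le\ell^{2\ell}n^{-\ell}\le P^{-2}.$$
Define
$$R_p(\phi)=\sum_{p\theta=\phi}|H(\theta)|^{2\ell}=p\sum_{t\in\bZ}a(pt)e(t\phi),\qquad r_p=p\sum_{t\in\bZ}|a(pt)|.$$
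Then $0\le R_p\le r_p$. A nonzero $s$ in the support of $a$ has at most $2n$ prime factors, so
\begin{equation}\label{Eqrp}
\sum_pr_p\ll P\big(P|a(0)|+n\big)\ll Pn.
\end{equation}

\smallskip
\emph{Step 2: a bound for each pair of primes.} The number of $\theta\in\Omega$ with $p\theta=\phi$ is at most $\epsilon^{-2\ell}R_p(\phi)$. This has two consequences. First, $R_p\ge\epsilon^{2\ell}$ wherever $G_p\neq0$. Second, by the Cauchy--Schwarz inequality on each fibre, every bounded measurable $\rho\ge0$ satisfies
$$\int_\bT|G_p|^2\rho\ll\frac{r_p}P\int_\bT|G(\theta)|^2\rho(p\theta)\di\theta.$$
It follows that
$$|\langle G_p,G_q\rangle|\ll\|G_p\|\Big(\int_\bT|G_q|^2R_p\Big)^{1/2}\ll\frac{\sqrt{r_pr_qN}}P\Big(\int_\bT|G(\theta)|^2R_p(q\theta)\di\theta\Big)^{1/2}.$$
Summing by the Cauchy--Schwarz inequality and using \eqref{Eqrp},
\begin{equation}\label{EqPairs}
\sum_{p,q}|\langle G_p,G_q\rangle|\ll n\sqrt N\Big(\sum_{p,q}\int_\bT|G(\theta)|^2R_p(q\theta)\di\theta\Big)^{1/2}.
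\end{equation}

\smallskip
\emph{Step 3: passing from primes to integers.} Let $L=\lceil4P\rceil$. Since $R_p\ge0$, we may enlarge the sum over $q\in\cP$ to a sum over integers with Fej\'er weights:
$$\sum_{q\in\cP}R_p(q\theta)\le2\sum_{q\in\bZ,\ |q|<L}\Big(1-\frac{|q|}L\Big)R_p(q\theta)\le2Lp\sum_{t\in\bZ}|a(pt)|K_L(t\theta).$$
We have $|G|\le|\wt F_1|$ and $L\ge n^{100M}$, so Corollary \ref{CorShort} applies to the terms with $t\ne0$. Together with \eqref{Eqrp} this gives
$$\sum_{p,q}\int_\bT|G(\theta)|^2R_p(q\theta)\di\theta\ll P\cdot Pn\cdot Nn^{-4}+P^3|a(0)|N\ll P^2Nn^{-3}.$$
By \eqref{EqPairs} and \eqref{EqBlockCS}, $\int_\bT\wt F\,\overline G\ll Nn^{-1/4}$. There are $O(\log^2n)$ blocks in $F_2$, so $\int_\bT\wt F_2\overline G=o(N)$. Insert this in \eqref{EqTwoRanges} and let $M\to\infty$.
\end{proof}

\subsection{Correlations with a twist}

Now suppose that $\alpha\ne0$, and fix $\kappa\ge0$ with $2^\kappa\alpha\in\bZ$. In this subsection implied constants depend only on $\alpha$ and $h$.

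We begin with an uncertainty principle. It is a variant of known bounds for anticommuting observables; see for instance \cite{HO22}. Matrix norms are operator norms.

\begin{lemma}\label{LemUncertainty}
Let $W_1,\dots,W_r$ be unitary operators on a Hilbert space, with $W_jW_l=\zeta_{jl}W_lW_j$ for scalars $\zeta_{jl}$. Then every vector $v$ satisfies
$$\sum_j|\langle W_jv,v\rangle|^2\le\|(\zeta_{jl})\|\,\|v\|^4.$$
\end{lemma}

\begin{proof}
Let $a_j=\overline{\langle W_jv,v\rangle}$ and $A=\sum_ja_jW_j$. Since $W_l^*W_j=\zeta_{jl}W_jW_l^*$,
$$\|Av\|^2=\sum_{j,l}\zeta_{jl}\big\langle\overline{a_l}W_l^*v,\ \overline{a_j}W_j^*v\big\rangle\le\|(\zeta_{jl})\|\sum_j|a_j|^2\|v\|^2.$$
Combine this with $\sum_j|a_j|^2=\langle Av,v\rangle\le\|Av\|\|v\|$.
\end{proof}

For $\xi\in\bR$ and $s\in\bZ$, define a unitary operator on $\ell^2(\bZ)$ by $W(\xi,s)v(m)=e(\xi m)v(m+s)$. Then
\begin{equation}\label{EqWeyl}
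W(\xi,s)W(\xi',s')=e(\xi's)W(\xi+\xi',s+s')=e(\xi's-\xi s')W(\xi',s')W(\xi,s).
\end{equation}
For $i\ge0$, $d\ge1$ and a prime $p$ dividing $2^d-1$, put
$$W_{p,i,d}=W\Big(\alpha p\,2^{-i}(1-2^{-d}),\ h\,2^i\,\frac{2^d-1}p\Big).$$
Given an integer $M\ge1$, let $\cP(P)$ be the set of primes $p\in(P,2P]$ with $p\equiv1\pmod{2^{\kappa+M}}$.

\begin{lemma}\label{LemCommutator}
There is $P_0=P_0(M,\alpha,h)\ge2$ such that the following holds for $P\ge P_0$. Let $d\ge\kappa+M$ be such that every $p\in\cP(P)$ divides $2^d-1$, and let $I$ be a set of $M$ consecutive nonnegative integers. Then for all $v\in\ell^2(\bZ)$,
$$\Exp_{p\in\cP(P)}\ \Exp_{i\in I}|\langle W_{p,i,d}v,v\rangle|^2\ll\frac{\|v\|^4}M.$$
\end{lemma}

\begin{proof}
Write $\nu=\#\cP(P)$ and $\gamma=\alpha h(1-2^{-d})$. By Lemma \ref{LemUncertainty}, it suffices to show that the commutation matrix $\zeta$ of these $M\nu$ operators has norm $O(\nu)$.

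Let $W_{p,i,d}=W(\xi,s)$ and $W_{q,j,d}=W(\xi',s')$, and put $A_p=(2^d-1)/p$. Then
$$\xi's=\alpha h2^{i-j}qA_p-\gamma2^{i-j}q/p.$$
We have $qA_p\equiv-1\pmod{2^{\kappa+M}}$ and $2^{\kappa+M}\alpha h2^{i-j}\in\bZ$. So the first term is congruent to $-\alpha h2^{i-j}$ modulo $1$, whatever $p$ and $q$ are. The same computation applies to $\xi s'$, and \eqref{EqWeyl} gives
$$\zeta_{(p,i),(q,j)}=\varepsilon_{ij}\,e\big(\gamma2^{j-i}p/q-\gamma2^{i-j}q/p\big),\qquad|\varepsilon_{ij}|=1.$$

Consider the $\nu\times\nu$ submatrix with $i,j$ fixed and $u=j-i\ge0$. Up to the factor $\varepsilon_{ij}$ and an error $O(2^{-u})$ in each entry, it is $Z=(e(\gamma2^up/q))_{p,q}$. Now
$$\nu^{-4}\|Z\|^4\le\nu^{-4}\operatorname{tr}\big((Z^*Z)^2\big)=\Exp_{q,q'}\Big|\Exp_pe\big(\gamma2^up(1/q-1/q')\big)\Big|^2.$$
By the prime number theorem in arithmetic progressions, the numbers $p/P$ with $p\in\cP(P)$ equidistribute in $[1,2]$ as $P\to\infty$. So the right side converges to
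$$\int_1^2\!\!\int_1^2\Big|\int_1^2e\big(\gamma2^ux(1/y-1/y')\big)\di x\Big|^2\di y\di y'\ll2^{-u}.$$
The convergence is uniform for $0\le u<M$ and $|\alpha h|/2\le|\gamma|\le|\alpha h|$, by equicontinuity. Thus, for $P\ge P_0$, the submatrix has norm $O(2^{-u/4}\nu)$. The submatrices with $j<i$ are the adjoints of those with $j>i$. Splitting $\zeta$ according to the value of $j-i$, we get $\|\zeta\|\ll\nu\sum_{u\ge0}2^{-u/4}\ll\nu$.
\end{proof}

\begin{proposition}\label{PropTwisted}
The estimate \eqref{EqGoal} holds when $\alpha\ne0$.
\end{proposition}

\begin{proof}
Fix an integer $M\ge1$. Let $\cP$ be the union of the sets $\cP(P)$ over finitely many scales $P=P_0,2P_0,4P_0,\dots$, enough of them that $\cL=\sum_{p\in\cP}1/p\ge M$. Choose $D\ge\kappa+M$ such that every $p\in\cP$ divides $2^D-1$. These choices do not depend on $n$, and the terms $o(\cdot)$ below may depend on them.

Put
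$$g(x)=\Exp_{0\le i<n}c_i\,e(\alpha x/2^i)f_N(x+2^ih),$$
so that $|g|\le1$ and $\Sigma=\sum_xf_N(x)g(x)$. By Lemma \ref{LemTK} and the Cauchy--Schwarz inequality,
\begin{equation}\label{EqTKTwisted}
|\Sigma|\le\frac1\cL\sum_{p\in\cP}\Big|\sum_{1\le m\le N/p}f(m)g(pm)\Big|+O\Big(\frac N{\sqrt M}\Big).
\end{equation}

Fix one of the scales $P$, and let $v=f_{N/P}$ and $p\in\cP(P)$. Since $\sum_{x>N}|g(x)|\ll N/n$, the inner sum in \eqref{EqTKTwisted} equals $\Exp_{0\le i<n}c_iY_{p,i}+o(N)$, where
$$Y_{p,i}=\sum_mv(m)\,e(\alpha pm/2^i)f_N(pm+2^ih).$$
Set $c_i=0$ for $i\ge n$. Shifting the index $i$ by bounded amounts,
\begin{equation}\label{EqShift}
\Exp_{0\le i<n}c_iY_{p,i}=\Exp_{0\le i<n}\ \Exp_{0\le t<M}c_{i+tD}Y_{p,i+tD}+o(N).
\end{equation}

The number $s_t=h2^i(2^{tD}-1)/p$ is an integer, and $2^{i+tD}h=2^ih+ps_t$. Substituting $m\mapsto m-s_t$ gives
$$Y_{p,i+tD}=\sum_mf_N(pm+2^ih)\,z_t(m),$$
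where $z_t$ is a unimodular multiple of $W(\alpha p2^{-i-tD},-s_t)v$. The first factor no longer depends on $t$, so the Cauchy--Schwarz inequality gives
$$\Big|\Exp_{0\le t<M}c_{i+tD}Y_{p,i+tD}\Big|^2\ll\frac NP\Exp_{0\le t,t'<M}|\langle z_t,z_{t'}\rangle|.$$
The terms with $t=t'$ contribute $\|v\|^2/M$ to the last average. For $t<t'$, \eqref{EqWeyl} gives
$$|\langle z_t,z_{t'}\rangle|=|\langle W_{p,\,i+tD,\,(t'-t)D}\,v,v\rangle|.$$
Average this over $p\in\cP(P)$ and $0\le i<n$. Cut the range of $i$ into intervals of length $M$, discarding fewer than $M$ values, and apply Lemma \ref{LemCommutator} with $d=(t'-t)D$ on each interval. The average is then $O\big((M^{-1/2}+M/n)\|v\|^2\big)$.

Since $\|v\|^2\le N/P$, we conclude from \eqref{EqShift} that
$$\Exp_{p\in\cP(P)}\Big|\sum_{1\le m\le N/p}f(m)g(pm)\Big|\ll\frac NPM^{-1/4}+o(N).$$
As $\sum_P\#\cP(P)/P\le2\cL$, \eqref{EqTKTwisted} now gives $|\Sigma|\ll NM^{-1/4}+o(N)$. Let $n\to\infty$ and then $M\to\infty$.
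\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCorr}]
Propositions \ref{PropUntwisted} and \ref{PropTwisted} establish \eqref{EqGoal} for every $\alpha\in\bZ[\frac12]$. Choose each $c_i$ of modulus $1$ so that the $i$-th term of \eqref{EqGoal} is nonnegative. This gives the theorem.
\end{proof}

\begin{thebibliography}{BBCMW01}

\bibitem[BBCMW01]{BBCMW01} R. Beals, H. Buhrman, R. Cleve, M. Mosca, and R. de Wolf, \emph{Quantum lower bounds by polynomials}, J. ACM \textbf{48} (2001), 778--797.

\bibitem[Bop97]{Bop97} R. B. Boppana, \emph{The average sensitivity of bounded-depth circuits}, Inform. Process. Lett. \textbf{63} (1997), 257--261.

\bibitem[Bou13a]{B13a} J. Bourgain, \emph{M\"obius--Walsh correlation bounds and an estimate of Mauduit and Rivat}, J. Anal. Math. \textbf{119} (2013), 147--163.

\bibitem[Bou13b]{B13b} J. Bourgain, \emph{On the Fourier--Walsh spectrum of the Moebius function}, Israel J. Math. \textbf{197} (2013), 215--235.

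\bibitem[Bou16]{B16} J. Bourgain, \emph{On the Fourier--Walsh spectrum of the Moebius function, II}, J. Anal. Math. \textbf{128} (2016), 355--367.

\bibitem[BSZ13]{BSZ13} J. Bourgain, P. Sarnak, and T. Ziegler, \emph{Disjointness of M\"obius from horocycle flows}, From Fourier analysis and number theory to Radon transforms and geometry, Dev. Math., vol. 28, Springer, 2013, 67--83.

\bibitem[Gre12]{G12} B. Green, \emph{On (not) computing the M\"obius function using bounded depth circuits}, Combin. Probab. Comput. \textbf{21} (2012), 942--951.

\bibitem[HO22]{HO22} M. B. Hastings and R. O'Donnell, \emph{Optimizing strongly interacting fermionic Hamiltonians}, Proc. 54th ACM Symposium on Theory of Computing, 2022.

\bibitem[HWZ19]{HWZ19} W. Huang, Z. Wang, and G. Zhang, \emph{M\"obius disjointness for topological models of ergodic systems with discrete spectrum}, J. Mod. Dyn. \textbf{14} (2019), 277--290.

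\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ., vol. 53, 2004.

\bibitem[Kal11]{Kal11} G. Kalai, \emph{The $AC^0$ prime number conjecture}, Combinatorics and more (blog), 2011.

\bibitem[KKV26]{KKV26} G. Kalai, M. Kumar, and B. L. Volk, \emph{M\"obius-pseudorandomness for algebraic circuits}, preprint (2026), arXiv:2611.21201.

\bibitem[K\'at86]{K86} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem[KMT23]{KMT23} O. Klurman, A. P. Mangerel, and J. Ter\"av\"ainen, \emph{Multiplicative functions in short arithmetic progressions}, Proc. Lond. Math. Soc. (3) \textbf{127} (2023), 366--446.

\bibitem[MR16]{MR16} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. (2) \textbf{183} (2016), 1015--1056.

\bibitem[MRT15]{MRT15} K. Matom\"aki, M. Radziwi\l\l, and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory \textbf{9} (2015), 2167--2196.

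\bibitem[MR10]{MR10} C. Mauduit and J. Rivat, \emph{Sur un probl\`eme de Gelfond: la somme des chiffres des nombres premiers}, Ann. of Math. (2) \textbf{171} (2010), 1591--1646.

\bibitem[MV07]{MV07} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative number theory I. Classical theory}, Cambridge University Press, 2007.

\bibitem[Ope26a]{O26a} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026, github.com/openai/math.

\bibitem[Ope26b]{O26b} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, 24 September 2026, github.com/openai/math.

\bibitem[Tao16]{T16} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\end{thebibliography}

\end{document}
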